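# De Giorgi's structure theorem in all Carnot groups and sub-Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a set of locally finite perimeter in an arbitrary Carnot group has, at almost every point of its boundary, a unique blow-up, which is a vertical half-space. Its essential boundary is therefore intrinsically rectifiable. The theorem holds more generally for every smooth bracket-generating family of vector fields. It yields Rademacher's theorem for intrinsic Lipschitz graphs of codimension one in all Carnot groups, and a structure theorem for normal currents tangent to bracket-generating distributions.

## 1. Introduction

Let $X_1,\dots,X_m$ be smooth vector fields on a connected open set $\Omega\subset\mathbb R^n$ whose iterated brackets span $\mathbb R^n$ at every point. Let $d$ be the Carnot–Carathéodory distance and $B(p,r)$ its balls. A Borel set $E$ has *locally finite perimeter* if the distributions $X_i1_E$ are Radon measures. We write
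$$D1_E=(X_11_E,\dots,X_m1_E)=\nu_E\,|D1_E|.$$
A function $u$ is $C^1_X$ if $u$ and its distributional gradient $Xu=(X_1u,\dots,X_mu)$ are continuous. A *$C^1_X$ hypersurface* is locally the zero set of such a function with $Xu\neq0$.

Alberti, Massaccesi and Stepanov [AMS] showed that normal currents tangent to a non-involutive distribution must be diffuse, and they studied the geometry of their boundaries. For bracket-generating distributions these currents are superpositions of sets of finite perimeter (Corollary D). Describing their boundaries thus leads to a central open problem of sub-Riemannian geometric measure theory: does De Giorgi's rectifiability theorem hold?

### Previous results

- Franchi, Serapioni and Serra Cassano proved it in Heisenberg groups [FSS1] and in Carnot groups of step 2 [FSS2]. Marchi [Ma] extended it to groups of type $\star$. Ambrosio, Ghezzi and Magnani [AGM] proved the blow-up theorem at points of a manifold where the tangent cone is a group of step 2.
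- These proofs use that sets with constant normal are half-spaces. This fails already in the Engel group [FSS2, Example 3.2], where the problem remained open.
- In general Carnot groups, Ambrosio, Kleiner and Le Donne [AKL] showed that at almost every point *some* blow-up is a half-space. Don, Le Donne, Moisala and Vittone [DLMV] covered the reduced boundary by sets with a weak cone property.
- Bellettini and Le Donne [BL] proved rectifiability of sets with *constant* normal in step at most 4.

### New results

We solve the problem with no assumption on step, rank or equiregularity.

**Theorem A.** *Let $E\subset\Omega$ have locally finite perimeter.*

*(a) For $|D1_E|$-a.e. $p$ there is a linear form $\ell_p$ on $\mathbb R^n$ with $(\ell_p(X_i(p)))_{i}=\nu_E(p)$ such that*
$$\lim_{r\to0}\frac{\big|\big(E\,\triangle\,\{y:\ell_p(y-p)>0\}\big)\cap B(p,r)\big|}{|B(p,r)|}=0 .$$

*(b) The measure $|D1_E|$ is concentrated on countably many compact sets $F_j$, and near each $F_j$ there is a $C^1_X$ function $u_j$ with $u_j=0$ and $Xu_j=\nu_E$ on $F_j$.*

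The statement is local, so it holds on manifolds.

**Corollary B.** *In every Carnot group, for $|D1_E|$-a.e. $p$, the sets $\delta_{1/r}(p^{-1}E)$ converge in $L^1_{\rm loc}$ to the vertical half-space with inner normal $\nu_E(p)$. In every equiregular space of Hausdorff dimension $Q$, the essential boundary of $E$ is covered, up to an $\mathcal H^{Q-1}$-null set, by countably many $C^1_X$ hypersurfaces.*

Thus "property $\mathcal R$", which is a hypothesis in the theory of BV functions of [DV2] (see also [DM]), always holds.

**Corollary C.** *Let a Carnot group be split as $\mathbb W\cdot\mathbb L$, with $\mathbb L$ a horizontal line. Then every intrinsic Lipschitz function $\mathbb W\to\mathbb L$ is intrinsically differentiable almost everywhere.*

This was known in groups of type $\star$ [FMS]. In codimension two it is false in general [JNV].

**Corollary D.** *Suppose the $X_i$ are pointwise independent, and put $v=X_1\wedge\dots\wedge X_m$. Every normal $m$-current $T$ tangent to their span has the form $T=u\,v\,\mathcal L^n$. With $E_t=\{u>t\}$,*
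$$\partial T=-u\,(\operatorname{div}v)\,\mathcal L^n-\int_{\mathbb R}w_t\,|D1_{E_t}|\,dt .$$
*For a.e. $t$, the measure $|D1_{E_t}|$ is concentrated on countably many $C^1_X$ hypersurfaces, and $w_t$ is a simple $(m-1)$-vector spanning their horizontal tangent spaces.*

### Method

We prove a Carleson estimate for the locations and scales at which $E$ is far from all half-spaces (Theorem 4.2). If it failed, we would obtain a translation-invariant measure on the non-flat sets with constant normal in a free nilpotent group.

Now stretch one horizontal direction by a factor $L$. This costs a factor $L$ in perimeter, and aligning the direction with the boundary costs another factor $L$. So the measure grows at most like $L^2$ along the boundary. On the other hand, non-flatness makes the perimeter density along some flow a nonconstant nonnegative polynomial. This forces growth at least $L^3$.

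Polynomials obtained by conjugating the normal come from [AKL], and the cone property in Lemma 2.1 from [BL]. Stretch automorphisms were used in the Heisenberg group by Naor and Young [NY]. We also use the Palm measure construction [Me]. The passage from (a) to (b) follows [FSS2].

### Standard facts

We use the lifting theorem of [RS], the ball-box and doubling theorems of [NSW], and the following two results.

**(F1) Compactness** ([GN]; [DV1, Theorem 3.6]). If $u_j$ and $X_iu_j$ have locally bounded mass, then $(u_j)$ is precompact in $L^1_{\rm loc}$. This remains true if the fields depend on $j$ and converge in $C^\infty_{\rm loc}$ to the generators of a Carnot group.

**(F2) Density estimates** ([Am]; see [AGM] for vector fields). The measure $|D1_E|$ is asymptotically doubling, so $|D1_E|$-a.e. $p$ is a Lebesgue point of $\nu_E$. At $|D1_E|$-a.e. $p$, both $E$ and its complement have positive lower density, and $|D1_E|(B(p,r))=O(|B(p,r)|/r)$. In equiregular spaces, $|D1_E|$ has the same null sets as $\mathcal H^{Q-1}$ restricted to the essential boundary.

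## 2. A Liouville theorem on free nilpotent groups

Let $V=\mathbb R^m$, $m\ge2$, with basis $e_1,\dots,e_m$ and unit sphere $\mathbb S$. Let $\mathfrak g$ be the free nilpotent Lie algebra of step $s$ generated by $V$, with a Euclidean norm making the layers orthogonal. Let $G$ be the corresponding group, in exponential coordinates. Elements of $\mathfrak g$ act as left-invariant vector fields, and Lebesgue measure is bi-invariant. Write $\pi:G\to V$ for the projection and $B_R$ for the Carnot–Carathéodory ball about $0$.

Every $A\in GL(V)$ extends to an automorphism of $\mathfrak g$ and $G$, with Jacobian $J_A$. The norm $\|A\|$ is always the operator norm on $V$, so $A(B_R)\subset B_{\|A\|R}$. The scalar $r$ extends to the dilation $\delta_r$, which commutes with every $A$.

Let $\mathcal X=\{h\in L^\infty(G):0\le h\le1\}$ with the weak* topology. It is compact, and we fix a metric on it. The operations
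$$\tau_gh=h(g\,\cdot)\qquad\text{and}\qquad h\mapsto h\circ A$$
are jointly continuous. We use the following subsets of $\mathcal X$.

- For $\nu\in\mathbb S$, $\mathcal C_\nu$ consists of the indicator functions $h$ with $Yh\geq0$ whenever $Y\in V$ and $\langle Y,\nu\rangle\ge0$. Put $\mathcal C=\bigcup_\nu\mathcal C_\nu$.
- $\mathcal F\subset\mathcal C$ consists of the *flat* functions $1_{\{\langle\pi g,\nu\rangle>c\}}$, where $\nu\in\mathbb S$ and $c\in[-\infty,\infty]$.

For $h\in\mathcal C_\nu$ we have $Yh=0$ when $Y\perp\nu$. The derivative $\nu h$ is a positive measure, locally bounded uniformly in $h$. By (F1), $\mathcal C$ is compact. So is $\mathcal F$, and both are invariant under the two operations.

A star denotes removal of $\mathcal F$, as in $\mathcal X^*$, $\mathcal C^*$, $\mathcal C^*_\nu$. On $\mathcal C^*$ the normal $\nu(h)$ is unique, continuous and translation invariant.

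Put $X=e_1$ and $x(g)=\langle\pi g,X\rangle$. For $Y\in\mathbb S$ and $L\ge1$, let $A_{Y,L}$ multiply $Y$ by $L$ and fix $Y^\perp$. For $R\geq1$, let $\mathcal K_R$ be the set of $h\in\mathcal C_X$ for which there are $p,p'\in\overline B_R$ with
$$p\in\operatorname{spt}h,\qquad p'\in\operatorname{spt}(1-h),\qquad x(p')-x(p)\ge1/R .$$

**Lemma 2.1.**

*(a) Each $\mathcal K_R$ is a compact subset of $\mathcal C_X^*$, and every compact subset of $\mathcal C_X^*$ lies in some $\mathcal K_R$.*

*(b) If $h\in\mathcal K_R$ and $Y\perp X$, then $h\circ A_{Y,L}\in\mathcal K_R$.*

*(c) For each $h\in\mathcal C^*$ there are $g$ and $A$ with $(\tau_gh)\circ A\in\mathcal K_2$.*

*Proof.* Let $\Gamma$ be the interior of the semigroup generated by $\{\exp Y:Y\in V,\ \langle Y,X\rangle\ge0\}$. By Chow's theorem, some polynomial map $(t_j)\mapsto\exp(t_1e_{i_1})\cdots\exp(t_ke_{i_k})$ is onto $G$. It is then a submersion almost everywhere, in particular at a point with all $t_j>0$. So $\Gamma\ne\emptyset$, and $0\in\overline\Gamma$ by dilation invariance.

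If $h\in\mathcal C_X$, then $h(g)\le h(g')$ for a.e. pair with $g^{-1}g'\in\Gamma$. Hence $h=1$ a.e. on $p\Gamma$ for $p\in\operatorname{spt}h$, and $h=0$ a.e. on $p'\Gamma^{-1}$ for $p'\in\operatorname{spt}(1-h)$. These properties pass to limits, so $\mathcal K_R$ is closed.

A function $h\in\mathcal C_X$ is non-flat exactly when there are such points with $x(p)<x(p')$. The condition that a support meets a given open set is open in $\mathcal X$. So each $h\in\mathcal C_X^*$ has a relative neighbourhood inside some $\mathcal K_R$. This proves (a).

For (b), composition with $A_{Y,L}$ preserves $\mathcal C_X$, while $A_{Y,L}^{-1}$ preserves $x$ and maps $\overline B_R$ into itself.

For (c), rotate, translate and dilate so that $h\in\mathcal C_X$, $p=0$ and $x(p')=1$. Let $A$ fix $X$ and multiply $X^\perp$ by $L$. Then $A^{-1}p'\to\exp X$ as $L\to\infty$, so $h\circ A\in\mathcal K_2$ for large $L$. ∎

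**Theorem 2.2.** *Let $\mathbf m$ be a translation-invariant Radon measure on $\mathcal X^*$, concentrated on $\mathcal C^*$. Suppose that for every compact $\mathcal K\subset\mathcal X^*$,*
$$\mathbf m\{h:h\circ A\in\mathcal K\}\le C_{\mathcal K}\|A\|\qquad\text{for all }A\in GL(V).\tag{2.1}$$
*Then $\mathbf m=0$.*

*Proof.* **Step 1: fixing the normal.** Let $\mathcal O_\nu=\{O\in O(V):OX=\nu\}$, with its invariant probability measure. Define a Radon measure $\mathbf n$ on $\mathcal C_X^*$ by
$$\int\Phi\,d\mathbf n=\int\!\!\int_{\mathcal O_{\nu(h)}}\Phi(h\circ O)\,dO\,d\mathbf m(h).$$
It suffices to show that $\mathbf n=0$.

For any Borel map $\nu\mapsto O_\nu\in O(V)$, the image of $\mathbf m$ under $h\mapsto h\circ O_{\nu(h)}$ is translation invariant. If $O_\nu$ takes finitely many values, this follows from $\tau_g(h\circ O)=(\tau_{Og}h)\circ O$ and the invariance of $\nu(h)$. The general case follows by approximation. Since $\mathbf n$ is an average of such images, it is translation invariant.

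We claim that for every unit vector $Y\perp X$ and every compact $\mathcal K\subset\mathcal X^*$,
$$\mathbf n\{h:h\circ A_{Y,L}\in\mathcal K\}\le C_{\mathcal K}L^2\qquad(L\geq1).\tag{2.2}$$
Consider the compact set $\mathcal K'=\{h\circ A:h\in\mathcal K,\ \|A^{\pm1}\|\le3\}$. We have $OA_{Y,L}=A_{OY,L}O$. If $Y'\in\mathbb S$ and $|Y'-OY|\le1/L$, then $\|A_{Y',L}-A_{OY,L}\|\le2$, so $A_{OY,L}^{-1}A_{Y',L}$ and its inverse have norm at most 3. Therefore
$$h\circ O\circ A_{Y,L}\in\mathcal K\quad\Longrightarrow\quad h\circ A_{Y',L}\in\mathcal K'.$$
For random $O\in\mathcal O_{\nu}$, the vector $OY$ is uniformly distributed on the equator $\mathbb S\cap\nu^\perp$. The $1/L$-neighbourhood of a subset of the equator has spherical measure at least $c/L$ times the equatorial measure of that subset. So the left side of (2.2) is at most
$$CL\int_{\mathbb S}\mathbf m\{h:h\circ A_{Y',L}\in\mathcal K'\}\,dY',$$
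and (2.1) gives (2.2).

**Step 2: the Palm measure.** Let $\Sigma\subset\mathcal C_X^*$ be the support of $\mathbf n$. There is a Radon measure $\mathbf p$ on $\Sigma$ such that
$$\int\!\!\int\Psi(g,\tau_gh)\,d(Xh)(g)\,d\mathbf n(h)=\int\!\!\int\Psi(g,h)\,dg\,d\mathbf p(h).\tag{2.3}$$
Indeed, the left side defines a Radon measure on $G\times\Sigma$. Since $\mathbf n$ is invariant, this measure is invariant under left translations of the first factor. Uniqueness of Haar measure gives (2.3).

Fix a unit vector $Y\perp X$. We prove by induction on $k$ that $Z=(\operatorname{ad}X)^kY$ annihilates every $h\in\Sigma$. This holds for $k=0$. Assume it for $k$, and put
$$\theta_t=\tau_{\exp tZ},\qquad \xi_t=e^{t\operatorname{ad}Z}X .$$
Each $h\in\Sigma$ is invariant under right translation by $\exp tZ$. Hence $\xi_th$ is the image of the measure $Xh$ under $g\mapsto g\exp(-tZ)$. By (2.3),
$$\int\!\!\int\Psi(g,\tau_gh)\,d(\xi_th)(g)\,d\mathbf n(h)=\int\!\!\int\Psi(g,\theta_{-t}h)\,dg\,d\mathbf p(h).\tag{2.4}$$
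By nilpotency, $\xi_t$ is a linear combination of $\xi_0,\dots,\xi_s$ with coefficients polynomial in $t$. Taking $\Psi=1_{B_1}\otimes1_{\mathcal B}$, we see that *$t\mapsto\mathbf p(\theta_t\mathcal B)$ is a nonnegative polynomial* for every relatively compact Borel set $\mathcal B\subset\Sigma$.

**Step 3: quadratic growth.** Let $\mathcal B\subset\Sigma$ be compact, and put $\mathcal B_L=\bigcup_{|t|\le L}\theta_t\mathcal B$. We claim that
$$\mathbf p(\mathcal B_L)\le C_{\mathcal B}L^2\qquad(L\ge1).\tag{2.5}$$
Choose $R$ with $\mathcal B\subset\mathcal K_R$, and put $A=A_{Y,L}$. Then $AX=X$ and $AZ=LZ$. By (2.3),
$$J_A|B_1|\,\mathbf p(\mathcal B_L)=\int\!\!\int_{A(B_1)}1_{\mathcal B_L}(\tau_gh)\,d(Xh)(g)\,d\mathbf n(h).$$
The inner integral is at most
$$(Xh)(A(B_1))=J_A\,\big(X(h\circ A)\big)(B_1)\le CJ_A.$$
If it is nonzero, then $\tau_{Ab}h=\theta_th'$ for some $b\in B_1$, $|t|\le L$ and $h'\in\mathcal B$. Composing with $A$ gives
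$$\tau_b(h\circ A)=\theta_{t/L}(h'\circ A).$$
By Lemma 2.1(b), $h'\circ A\in\mathcal K_R$. So $h\circ A$ lies in a compact subset of $\mathcal X^*$ that does not depend on $L$. Now (2.2) gives (2.5).

**Step 4: $\mathbf p$ is invariant under $\theta_t$.** By (2.5), the polynomials of Step 2 have degree at most two:
$$\mathbf p(\theta_t\mathcal B)=\mathbf p(\mathcal B)+t\,\mathbf p_1(\mathcal B)+t^2\,\mathbf p_2(\mathcal B).$$
Here $\mathbf p_1$ and $\mathbf p_2$ are signed measures on each compact set. Nonnegativity of the polynomials gives $\mathbf p_2\ge0$ and $\mathbf p_1\ll\mathbf p_2$. Replacing $t$ by $t+1$ gives
$$\mathbf p_2(\theta_1\mathcal B)=\mathbf p_2(\mathcal B),\qquad \mathbf p_1(\theta_1\mathcal B)=\mathbf p_1(\mathcal B)+2\,\mathbf p_2(\mathcal B).$$
Thus $w=d\mathbf p_1/d\mathbf p_2$ satisfies $w\circ\theta_1=w+2$ on a $\theta_1$-invariant Borel set of full $\mathbf p_2$-measure.

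Suppose $\mathbf p_2\ne0$. Choose a compact subset $\mathcal B$ of that invariant set with $\mathbf p_2(\mathcal B)>0$, on which $w$ oscillates by less than 2. The sets $\theta_j\mathcal B$, $j\in\mathbb Z$, are disjoint. Hence
$$\mathbf p(\mathcal B_L)\ge\sum_{|j|\le L}\mathbf p(\theta_j\mathcal B)\ge\mathbf p_2(\mathcal B)\sum_{|j|\le L}j^2\ge cL^3 .$$
This contradicts (2.5). So $\mathbf p_2=\mathbf p_1=0$.

**Step 5: conclusion.** The right side of (2.4) is now independent of $t$. Take $\Psi(g,h)=\phi(g)\Phi(\tau_{g^{-1}}h)$ with $\phi\in C_c^\infty(G)$ and $\Phi\in C_c(\Sigma)$, and differentiate at $t=0$:
$$\int\Phi(h)\,\langle[Z,X]h,\phi\rangle\,d\mathbf n(h)=0 .$$
The pairing is continuous in $h$, so $[Z,X]h=0$ on $\Sigma$. This completes the induction.

Every $h\in\Sigma$ is therefore annihilated by the subalgebra $\mathfrak w$ generated by all $(\operatorname{ad}X)^kY$ with $Y\perp X$ and $k\geq0$. This subalgebra is stable under $\operatorname{ad}X$, so $\mathbb RX+\mathfrak w$ is a subalgebra containing $V$. Hence $\mathfrak w=\ker x$. Then $h$ is a monotone function of $x$, so it is flat. Thus $\Sigma=\emptyset$. ∎

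## 3. Anisotropic blow-ups for free vector fields

Let $N=\dim\mathfrak g$, and let $W_1,\dots,W_m$ be smooth vector fields on an open set $\widetilde\Omega\subset\mathbb R^N$. Let $\xi\mapsto W_\xi$ be the linear map sending each bracket of length at most $s$ in the $e_i$ to the same bracket in the $W_i$. We assume that the fields are *free*: $\xi\mapsto W_\xi(q)$ is an isomorphism $\mathfrak g\to\mathbb R^N$ for every $q$. Let $j(q)>0$ be its Jacobian.

Fix compact sets $K\subset\operatorname{int}K'$ and $K'\subset\widetilde\Omega$. Multiply all the $W_\xi$ by a cutoff equal to 1 near $K'$, so that their flows are defined on all of $\mathbb R^N$. Write $q\star\exp\xi$ for the time-one flow of $W_\xi$ from $q$. For $A\in GL(V)$ put
$$\Pi_{q,A}(g)=q\star Ag,\qquad \eta(A)=\|A\|^{s+1}\|A^{-1}\|^s .$$
Then $\|A\|\le\eta(A)$, $\eta(AA')\le\eta(A)\eta(A')$ and $\eta(\delta_rA)=r\eta(A)$.

**Lemma 3.1.** *Fix $R\geq1$. The following hold as $\eta(A)\to0$, uniformly in $q\in K'$.*

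*(a) $\Pi=\Pi_{q,A}$ is a diffeomorphism from $B_{3R}$ onto its image, with Jacobian $j(q)J_A(1+o(1))$.*

*(b) For $g,g'\in B_R$ we have $\Pi(g)\star Ag'=\Pi(\Theta(g,g'))$, where $\Theta(g,g')\to gg'$ with all derivatives.*

*(c) For each $\xi\in\mathfrak g$, the pullback $\Pi^*W_{A\xi}$ converges smoothly on $B_R$ to the left-invariant field $\xi$.*

*Proof.* Part (a) is the inverse function theorem, since $A(B_{3R})$ shrinks to $0$.

For $a,b$ near $0$, define $\Theta_q(a,b)$ by $(q\star a)\star b=q\star\Theta_q(a,b)$. By the Baker–Campbell–Hausdorff formula, $(q\star\delta_ra)\star\delta_rb$ and $q\star\delta_r(ab)$ have the same Taylor expansion in $r$ through order $s$. Thus, in exponential coordinates,
$$\Theta_q(\delta_ra,\delta_rb)=\delta_r(ab)+r^{s+1}F(q,r,a,b)$$
with $F$ smooth. Write $A=\delta_rA_0$ with $r=\|A\|$. Then
$$\Theta(g,g')=gg'+r^{s+1}A^{-1}F(q,r,A_0g,A_0g').$$
As operators on $\mathfrak g$, $A_0$ is uniformly bounded and $A^{-1}$ has norm at most $C\|A^{-1}\|^s$. So the error term and each of its derivatives are $O(\eta(A))$. This proves (b). Differentiating in $g'$ at $0$ gives (c). ∎

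Let $E\subset K$ be a Borel set whose perimeter $P(E)=|D1_E|(\mathbb R^N)$, taken with respect to the $W_i$, is finite and positive. Put $f=1_E$ and
$$f_{q,A}=f\circ\Pi_{q,A}\in\mathcal X,\qquad f_{q,r}=f_{q,\delta_r}.$$
We have the exact identity $f_{q,A}\circ A'=f_{q,AA'}$.

The next three statements hold as $\eta(A)\to0$, uniformly in $E$ and $q$. For $q\notin K'$ we have $f_{q,A}\to0$ uniformly, so such points play no role.

*Translations.* By Lemma 3.1(b) and a change of variables, uniformly for $g$ in bounded sets,
$$\operatorname{dist}\big(\tau_gf_{q,A},\,f_{q\star Ag,A}\big)\to0.\tag{3.1}$$
Moreover, $q\mapsto q\star Ag$ is a diffeomorphism of $\mathbb R^N$ with Jacobian $1+o(1)$.

*Derivatives.* Let $Y\in V$, $\phi\in C_c^\infty(B_R)$ and $q\in K'$. Integrate by parts, and use Lemma 3.1(a),(c) and $\operatorname{div}W_{AY}=O(\|A\|)$. This gives
$$\int\phi\circ\Pi_{q,A}^{-1}\;d(W_{AY}f)=j(q)J_A\big(\langle Yf_{q,A},\phi\rangle+o(1)\big).\tag{3.2}$$

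*Packing.* Given $S\subset K'$, choose a maximal family $q_1,\dots,q_k\in S$ for which the sets $\Pi_{q_i,A}(B_R)$ are disjoint. If $q\star Ag=q_i\star Ag'$ with $g,g'\in B_R$, then $q=\Pi_{q_i,A}(\Theta(g',g^{-1}))$. So the sets $\Pi_{q_i,A}(B_{3R})$ cover $S$, and
$$|S|\le C_R\,kJ_A.\tag{3.3}$$

## 4. The Carleson estimate

For $T>1$ and Borel $\mathcal U\subset\mathcal X$, define
$$M_{E,A,T}(\mathcal U)=\frac1{\|A\|P(E)}\int_{1/T}^1\big|\{q\in\mathbb R^N:f_{q,\delta_rA}\in\mathcal U\}\big|\,\frac{dr}{r^2}.$$
Constants in this section never depend on $E$, $A$ or $T$.

**Lemma 4.1.** *Let $\mathcal K\subset\mathcal X$ be compact. There are $\varepsilon,C>0$ such that the following hold whenever $\eta(A)\le\varepsilon$.*

*(a) If $\mathcal K$ contains no constant function, then $|\{q:f_{q,A}\in\mathcal K\}|\le C\|A\|P(E)$.*

*(b) If $\mathcal K\cap\mathcal C=\emptyset$, then $M_{E,A,T}(\mathcal K)\le C$.*

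*Proof.* It suffices to treat a small neighbourhood $\mathcal U$ of each $h_0\in\mathcal K$.

(a) Choose $Y\in\mathbb S$, $\phi$ and $\mathcal U$ such that $\langle Yh,\phi\rangle\ge c>0$ on $\mathcal U$. Sum (3.2) over a packing of $\{q:f_{q,A}\in\mathcal U\}$. This gives
$$kJ_A\le C|W_{AY}f|(\mathbb R^N)\le C\|A\|P(E).$$
Now use (3.3).

(b) Suppose that each $Yh_0$, $Y\in V$, is nonnegative or nonpositive. Then the closed convex cone $\{Y:Yh_0\ge0\}$ and its opposite cover $V$, so this cone contains a half-space. Since $h_0\notin\mathcal C$, one of the two cases below must therefore occur.

In both cases put $S_r=\{q:f_{q,\delta_rA}\in\mathcal U\}$ for $0<r\le1$. Once $R$ is chosen, take a packing $q_1,\dots,q_k$ of $S_r$, and write $\Pi_i=\Pi_{q_i,\delta_rA}$ and $J=J_{\delta_rA}$.

*Case 1: some $Yh_0$, $Y\in\mathbb S$, is neither nonnegative nor nonpositive.* Choose $\phi_\pm\in C_c^\infty(B_R)$ with $0\le\phi_\pm\le\frac12$, and $\mathcal U$, such that $\pm\langle Yh,\phi_\pm\rangle\ge c>0$ on $\mathcal U$.

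Call a smooth function $\psi$ *$\rho$-admissible* if $|\psi|\le1$ and $|W_{\delta_\rho A\xi}\psi|\le|\xi|$ for all $\xi\in\mathfrak g$. Put
$$I(\rho)=\sup\Big\{\int\psi\,d(W_{AY}f):\psi\text{ is $\rho$-admissible}\Big\}.$$
This is a monotone function with values in $[0,\|A\|P(E)]$.

Let $\Lambda$ be a large constant, and let $\psi$ be $\Lambda r$-admissible. Then $|W_{\delta_rA\xi}\psi|\le|\xi|/\Lambda$, so $|\psi-\psi(q_i)|\le\frac12$ on $\Pi_i(B_R)$. For each $i$, add $\phi_+\circ\Pi_i^{-1}$ to $\psi$ if $\psi(q_i)\le0$, and subtract $\phi_-\circ\Pi_i^{-1}$ otherwise.

The resulting function $\psi'$ satisfies $|\psi'|\le1$. By Lemma 3.1(c), $|W_{\delta_rA\xi}\psi'|\le C|\xi|$ with $C$ independent of $\Lambda$. So $\psi'$ is $r/\Lambda$-admissible if $\Lambda\geq C$. By (3.2), each modification increases the integral by at least $c'J/r$. With (3.3) we get
$$|S_r|/r\le C\big(I(r/\Lambda)-I(\Lambda r)\big).$$
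The integral of the right side against $dr/r$ telescopes, and is at most $2C\log\Lambda\cdot\|A\|P(E)$.

*Case 2: $h_0$ is not an indicator function.* Choose $R$ such that $h_0$ is not an indicator function on $B_{R/3}$. For $u:\mathbb R^N\to[0,1]$ whose derivatives $W_lu$ are measures, put
$$\kappa_\rho(u)=\sum_{l=1}^m|W_{Ae_l}u|+\rho^{-1}|u-f|\,\mathcal L^N,\qquad I(\rho)=\inf_u\kappa_\rho(u)(\mathbb R^N).$$
The function $I$ is monotone. Taking $u=f$ gives $0\le I\le m\|A\|P(E)$.

We claim that for every $b>0$ there are $\Lambda\geq1$, $\mathcal U$ and $\varepsilon$ such that, for all $u$, all $r\leq1$ and all $q\in S_r$,
$$\kappa_{r/\Lambda}(u)\big(\Pi_{q,\delta_rA}(B_{R/2})\big)\ge bJ/r.\tag{4.1}$$
Otherwise, take counterexamples with $\Lambda\to\infty$, $\eta(A)\to0$ and $f_{q,\delta_rA}\to h_0$. By Lemma 3.1 and (F1), the pullbacks of $u$ are precompact in $L^1(B_{R/3})$. Their $L^1$ distance there from $f_{q,\delta_rA}$ is $O(b/\Lambda)$. So $h_0$ is a strong limit of indicator functions on $B_{R/3}$, a contradiction.

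Fix $\phi\in C_c^\infty(B_R)$ with $0\le\phi\le1$ and $\phi=1$ on $B_{R/2}$. Let $\chi=\sum_i\phi\circ\Pi_i^{-1}$. The product rule and Lemma 3.1 give
$$\kappa_r\big((1-\chi)u\big)(\mathbb R^N)\le\int(1-\chi)\,d\kappa_{r/\Lambda}(u)+C_0\,kJ/r,$$
with $C_0$ independent of $b$ and $\Lambda$. Apply (4.1) with $b=C_0+1$ and take the infimum over $u$. This yields $kJ/r\le I(r/\Lambda)-I(r)$. Use (3.3) and integrate as in Case 1. ∎

We now replace $\mathcal C$ by $\mathcal F$ in Lemma 4.1(b).

**Theorem 4.2.** *For every compact $\mathcal K\subset\mathcal X^*$ there are $\varepsilon,C>0$ such that $M_{E,A,T}(\mathcal K)\le C$ whenever $\eta(A)\le\varepsilon$. In particular, taking $A=\delta_\varepsilon$,*
$$\int_0^\varepsilon\big|\{q:f_{q,r}\in\mathcal K\}\big|\,\frac{dr}{r^2}\le C\,P(E).$$

*Proof.* Choose a compact neighbourhood $\mathcal N$ of $\mathcal K_2$ in $\mathcal X^*$ that contains no constant function. Let $\varepsilon_0$ be given by Lemma 4.1(a) for $\mathcal N$, and put
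$$c_T=\sup\{M_{E,A,T}(\mathcal N):E\subset K,\ \eta(A)\le\varepsilon_0\}.$$
Then $c_T$ is nondecreasing, and $c_T\le C\log T<\infty$. Directly from the definition,
$$M_{E,A,T}\{h:h\circ A'\in\mathcal U\}\le\|A'\|\,M_{E,AA',T}(\mathcal U).\tag{4.2}$$

**Step 1: comparison.** We claim that for every compact $\mathcal K\subset\mathcal X^*$,
$$M_{E,A,T}(\mathcal K)\le C_{\mathcal K}(1+c_T)\qquad\text{if }\eta(A)\le\varepsilon_{\mathcal K}.\tag{4.3}$$
It suffices to work near each $h_0\in\mathcal K$. If $h_0\notin\mathcal C$, use Lemma 4.1(b).

If $h_0\in\mathcal C^*$, Lemma 2.1(c) provides $g$, $A'$ and a compact neighbourhood $\mathcal U$ of $h_0$ with $(\tau_g\mathcal U)\circ A'\subset\operatorname{int}\mathcal N$. Let $\eta(A)$ be small and put $q'=q\star\delta_rAg$. By (3.1),
$$f_{q,\delta_rA}\in\mathcal U\quad\Longrightarrow\quad f_{q',\delta_rA}\circ A'\in\mathcal N .$$
Changing variables from $q$ to $q'$ and using (4.2), we get $M_{E,A,T}(\mathcal U)\le2\|A'\|c_T$. This proves (4.3).

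**Step 2: $c_T$ is bounded.** Suppose that $c_T\to\infty$. For $0<a<1$, replacing $A$ by $\delta_aA$ in $M_{E,A,T}$ amounts to replacing the interval $[1/T,1]$ by $[a/T,a]$. By Lemma 4.1(a), this decreases $M_{E,A,T}(\mathcal N)$ by at most $C\log(1/a)$.

Apply this with $a=1/c_T$ to almost extremal pairs $(E,A)$. For large $T$ we obtain $E_T$ and $A_T$ such that $\eta(A_T)\to0$ and the measures
$$\mathbf m_T=c_T^{-1}M_{E_T,A_T,T}$$
satisfy $\mathbf m_T(\mathcal N)\ge\frac12$. By (4.3), a subsequence converges vaguely on $\mathcal X^*$ to a Radon measure $\mathbf m$, and $\mathbf m(\mathcal N)\ge\frac12$. We check the hypotheses of Theorem 2.2.

- By Lemma 4.1(b), $\mathbf m$ is concentrated on $\mathcal C^*$.
- Let $\Phi\in C_c(\mathcal X^*)$ and $g\in G$, and put $q'=q\star\delta_rA_Tg$. By (3.1), there is a fixed compact $\mathcal K\subset\mathcal X^*$ with
$$\big|\Phi(\tau_gf_{q,\delta_rA_T})-\Phi(f_{q',\delta_rA_T})\big|\le o(1)\,1_{\mathcal K}(f_{q,\delta_rA_T}).$$
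The Jacobian of $q\mapsto q'$ tends uniformly to 1, and $\mathbf m_T(\mathcal K)$ is bounded. So $\mathbf m$ is translation invariant.
- Fix $A'\in GL(V)$ and a relatively compact open set $\mathcal U\subset\mathcal X^*$. Since $\eta(A_TA')\to0$, (4.2) and (4.3) give
$$\mathbf m\{h:h\circ A'\in\mathcal U\}\le\liminf\mathbf m_T\{h:h\circ A'\in\mathcal U\}\le C_{\overline{\mathcal U}}\,\|A'\|.$$
The constant does not depend on $A'$, so (2.1) holds.

Theorem 2.2 gives $\mathbf m=0$, a contradiction. Hence $c_T$ is bounded, and (4.3) proves the theorem. ∎

## 5. Proof of Theorem A

Let $Q$ now be the homogeneous dimension of $G$, and let $\widetilde B(q,r)$ denote the balls of the fields $W_i$. By the ball-box theorem [NSW], for $q\in K'$ and small $r$,
$$\Pi_{q,\delta_r}(B_{1/C})\subset\widetilde B(q,r)\subset\Pi_{q,\delta_r}(B_C),\qquad|\widetilde B(q,r)|\asymp r^Q.\tag{5.1}$$
For $\nu\in\mathbb S$, write $h_\nu=1_{\{\langle\pi g,\nu\rangle>0\}}$.

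**Proposition 5.1.** *In the setting of Section 3, $f_{q,r}\to h_{\nu_E(q)}$ in $L^1_{\rm loc}(G)$ as $r\to0$, for $|Df|$-a.e. $q$.*

*Proof.* Fix a compact $\mathcal K\subset\mathcal X^*$. By (3.1) and (5.1), there is a compact $\mathcal K'\subset\mathcal X^*$ such that, for small $r$,
$$f_{q,r}\in\mathcal K\quad\Longrightarrow\quad f_{q',r'}\in\mathcal K'\ \text{ for all }(q',r')\in\widetilde B(q,r)\times[r,2r].$$
Fix $k\in\mathbb N$. Let $S$ be the set of $q\in K$ such that $f_{q,r}\in\mathcal K$ for arbitrarily small $r$, and $|Df|(\widetilde B(q,r))\le kr^{Q-1}$ for all $r<1/k$.

For small $\rho$, the $5r$-covering lemma gives disjoint balls $\widetilde B(q_i,r_i)$, with $q_i\in S$, $r_i<\rho$ and $f_{q_i,r_i}\in\mathcal K$, whose fivefold enlargements cover $S$. Hence
$$|Df|(S)\le Ck\sum_ir_i^{Q-1}\le Ck\int_0^{2\rho}\big|\{q:f_{q,r}\in\mathcal K'\}\big|\,\frac{dr}{r^2}.$$
By Theorem 4.2, the right side tends to 0 with $\rho$. Exhaust $\mathcal X^*$ by compact sets and use (F2). It follows that at $|Df|$-a.e. $q$, every limit point $h\in\mathcal X$ of $f_{q,r}$ is flat.

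Assume also that $q$ satisfies (F2). The lower density bounds show that $0\in\operatorname{spt}h\cap\operatorname{spt}(1-h)$. So $h=h_\nu$ for some $\nu$.

Let $\langle Y,\nu_E(q)\rangle\ge0$ and $\phi\ge0$. By the Lebesgue point property and the upper perimeter bound, the left side of (3.2) with $A=\delta_r$ is at least $-o(r^Q)$. So $Yh\ge0$, and therefore $\nu=\nu_E(q)$.

Since $\mathcal X$ is compact, $f_{q,r}\to h_{\nu_E(q)}$ in $\mathcal X$. Weak* convergence of indicator functions to an indicator function is convergence in $L^1_{\rm loc}$. ∎

### Lifting

Return to the fields $X_i$ and the set $E$ of Theorem A. We may assume $m\geq2$, by adding a zero field. Fix $p_0\in\Omega$, and choose $s$ such that the brackets of length at most $s$ span at $p_0$.

By the Rothschild–Stein theorem [RS, Theorem 4], there are free vector fields of the form
$$W_i=X_i+\sum_la_{il}(y,t)\,\partial_{t_l}$$
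on a neighbourhood $U\times U'$ of $(p_0,0)$ in $\mathbb R^n\times\mathbb R^{N-n}$.

Let $K$ be a small closed Euclidean ball about $(p_0,0)$, and let $f$ be the indicator function of $(E\times U')\cap K$. This set has finite perimeter, and $Df=D1_E\otimes\mathcal L^{N-n}$ in the interior of $K$.

For $q=(p,t)$ and small $g$, the projection of $q\star g$ to $\mathbb R^n$ depends only on $p$ and $g$. Call it $p\star g$. For $q$ near $(p_0,0)$, bounded $g$ and small $r$, the value $f_{q,r}(g)=1_E(p\star\delta_rg)$ is thus independent of $t$. Proposition 5.1 and Fubini's theorem give
$$f_{(p,0),r}\to h_{\nu_E(p)}\qquad\text{for $|D1_E|$-a.e. $p$ near $p_0$}.\tag{5.2}$$

### Proof of (a)

Let $p$ satisfy (5.2), and put $q=(p,0)$ and $\nu=\nu_E(p)$.

Suppose $Y\in V$ and $\sum_iY_iX_i(p)=0$. Then $q\star\exp(rY)$ lies over $p$. So (3.1) gives $\tau_{\exp Y}h_\nu=h_\nu$, that is, $\langle Y,\nu\rangle=0$. Hence there is a linear form $\ell_p$ with $\ell_p(X_i(p))=\nu_i$ for all $i$. We take the one of least norm, which is Borel in $p$.

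Put $u_p(y)=\ell_p(y-p)$. For bounded $g$,
$$u_p(p\star\delta_rg)=r\langle\pi g,\nu_E(p)\rangle+O(|\ell_p|r^2).\tag{5.3}$$
Let $\Delta=E\,\triangle\,\{u_p>0\}$. By (5.1)–(5.3),
$$|(\Delta\times U')\cap\widetilde B(q,3r)|=o(r^Q).$$

It remains to project this estimate. Put $b(y,r)=|\{t:(y,t)\in\widetilde B(q,r)\}|$. Any two points $y,y'\in B(p,r)$ are joined by a horizontal curve of length less than $2r$. The lifted flow with the same controls maps the fibre over $y'$ to the fibre over $y$, with Jacobian $1+O(r)$. So $b(y,3r)\ge\frac12b(y',r)$ for small $r$.

Averaging over $y'\in B(p,r)$ gives $b(y,3r)\ge cr^Q/|B(p,r)|$. Integrating over $y\in\Delta\cap B(p,r)$ now gives $|\Delta\cap B(p,r)|=o(|B(p,r)|)$. ∎

### Proof of (b)

By the theorems of Lusin and Egorov, it suffices to consider a compact set $F$ near $p_0$ on which $\ell_p$ is continuous and (5.2) holds uniformly along dyadic $r$. We claim that
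$$u_p(p')=o(d(p,p'))\quad\text{uniformly for }p,p'\in F.\tag{5.4}$$

Let $p_k\neq p_k'$ be points of $F$ converging to $p$, and let $r_k$ be dyadic and comparable to $d(p_k,p_k')$. Lifting a short curve and using (5.1), we can write $p_k'=p_k\star\delta_{r_k}g_k$ with $g_k$ bounded. Pass to a subsequence with $g_k\to g$. Uniform convergence and (3.1) give $\tau_gh_{\nu_E(p)}=h_{\nu_E(p)}$. So $\langle\pi g,\nu_E(p)\rangle=0$, and (5.3) gives (5.4).

We finish with Whitney's construction. By local doubling and the smooth bump functions of [NS], the complement of $F$ has, near $F$, a smooth partition of unity $(\phi_j)$ with the following properties. The supports have bounded overlap. The support of $\phi_j$ has distance $r_j$ from $F$ and diameter at most $r_j$. Finally, $|X\phi_j|\le C/r_j$.

Choose $p_j\in F$ nearest to $\operatorname{spt}\phi_j$. Set $u=\sum_j\phi_ju_{p_j}$ off $F$, and $u=0$ on $F$. For $p,p'\in F$ we have
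$$(u_p-u_{p'})(y)=u_p(p')+(\ell_p-\ell_{p'})(y-p').$$
If $p$ and $p'$ lie within distance $O(r)$ of $y$, this is $o(r)$ by (5.4), and $X(u_p-u_{p'})(y)=o(1)$.

Let $\bar y\in F$ be nearest to $y\notin F$. Since $\sum_j\phi_j=1$ and $\sum_jX\phi_j=0$, we obtain
$$u(y)-u_{\bar y}(y)=o(d(y,F)),\qquad Xu(y)-Xu_{\bar y}(y)=o(1).$$
Hence $u(y)-u_p(y)=o(d(y,p))$ as $y\to p\in F$. So $u$ is continuous and differentiable along the flows of the $X_i$, with continuous derivatives, and $Xu=\nu_E$ on $F$. Thus $u\in C^1_X$. ∎

## 6. Proofs of the corollaries

**Corollary B.** In a Carnot group, $r^{-1}u_p(p\,\delta_rg)\to\langle\pi g,\nu_E(p)\rangle$ locally uniformly. So the first assertion is Theorem A(a). The second follows from Theorem A(b) and the last statement of (F2). ∎

**Corollary C.** This is the deduction used in [FMS]. The supergraph of an intrinsic Lipschitz function has locally finite perimeter [FMS]. By the cone condition, its essential boundary is the graph. So the blow-up statement of Corollary B holds at $\mathcal H^{Q-1}$-a.e. point of the graph, where $Q$ is the homogeneous dimension of the group.

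The rescaled functions at such a point vanish at the origin and are uniformly intrinsic Lipschitz. Hence they are locally equicontinuous [FS]. Their supergraphs converge to a vertical half-space, so the functions converge locally uniformly to an intrinsic linear function. This is intrinsic differentiability.

Finally, the projection to $\mathbb W$ of a ball of radius $r$ has measure $cr^{Q-1}$ [FS]. So the exceptional set projects to a null set. ∎

**Corollary D.** As in [AMS], write $T=v\mu$ with $\mu$ a signed measure. Let $\hat v_i$ be $v$ with the factor $X_i$ omitted. Then
$$-\partial T=(\operatorname{div}v)\,\mu+\sum_i(-1)^{i-1}\hat v_i\,X_i\mu .$$
The $\hat v_i$ are pointwise independent, so each $X_i\mu$ is a measure. By Friedrichs' commutator estimate, the mollifications of $\mu$ satisfy the bounds in (F1). Hence $\mu=u\mathcal L^n$ with $u\in L^1_{\rm loc}$.

By the coarea formula [GN], a.e. $E_t$ has locally finite perimeter, and $Du=\int\nu_{E_t}|D1_{E_t}|\,dt$. This gives the stated formula with
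$$w_t=\sum_i(-1)^{i-1}(\nu_{E_t})_i\,\hat v_i .$$
This multivector is simple and spans $\{\sum_iY_iX_i:Y\perp\nu_{E_t}\}$. Theorem A(b) completes the proof. ∎
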